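# Online Matching with Polylogarithmic Recourse per Vertex using Barrier Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** When clients arrive one at a time, a maximum matching to $n$ servers can be maintained only by revising earlier assignments. It is known that $O(\log^2 n)$ revisions per client suffice on average, but the best bound for an individual server has been $O(\sqrt n)$ since 2014. We give a polynomial-time barrier augmentation method (BAM) under which every server is reassigned $O(\log^2 n)$ times in the worst case, and every client is moved $O(\log^2 n)$ times with high probability. Randomization is necessary for the second guarantee, and both are within a logarithmic factor of optimal. They remain true when the servers in use must be independent in an arbitrary matroid.

## 1 Introduction

Many allocation systems admit requests one at a time, must respect hard capacities throughout, and should refuse a request only when it cannot be accommodated at all. This requires revising earlier assignments. Each revision interrupts a particular user and a particular device, and a small average number of revisions does not protect either of them. We ask whether a maximum allocation can be maintained while *every* participant is disturbed only polylogarithmically often. We know of no such guarantee for any of the following three problems.

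**Content delivery [3]:** Each arriving client lists the servers that can serve it, and each server handles one client. Admitting a client may force a chain of others to switch servers. No stream should be interrupted often, and no server should have to reload its content often.

**Routing to a gateway (cf. [7]):** Requests appear at the nodes of a directed network with unit-capacity arcs, and they need arc-disjoint routes to a gateway. A node keeps one forwarding entry for each incoming arc. No entry should be rewritten often.

**Partition into forests (cf. [6]):** The edges of a graph arrive online. They must be coloured from a fixed palette so that every colour class is a forest. No edge should be recoloured often.

### 1.1 Literature Review

Grove, Kao, Krishnan and Vitter [2] introduced online matching with reassignments and showed that $\Omega(n\log n)$ reassignments can be necessary in total. Chaudhuri, Daskalakis, Kleinberg and Lin [3] attained $O(n\log n)$ on forests and under random arrival order.

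Bosek, Leniowski, Sankowski and Zych [4] gave the first nontrivial bound for general bipartite graphs. Their algorithm steers augmenting paths away from frequently used servers, and it reassigns each server $O(\sqrt n)$ times. To our knowledge, this per-server bound has not been improved.

Bernstein, Holm and Rotenberg [5] proved that shortest augmenting paths make $O(n\log^2 n)$ reassignments in total. Buchbinder, Gupta, Hathcock, Karlin and Sarkar [6] extended this to matroid constraints by means of market prices. Both results are amortized, and necessarily so: shortest augmenting paths can reassign one server $\Omega(\sqrt n)$ times (Example 1). We know of no polylogarithmic bound for individual clients, or for individual elements of a matroid.

Other work imposes hard reassignment budgets and settles for approximately maximum matchings [8, 9, 10]. A lower bound for a "malicious" variant of the problem appears in [11].

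### 1.2 Contribution

We answer the question above affirmatively. BAM keeps an exactly maximum matching and guarantees

1. $O(\log^2 n)$ reassignments of **every server**, with certainty, compared with $O(\sqrt n)$ in [4];
2. $O(\log^2 n)$ moves of **every client**, with high probability, whereas [5] bounds only the average;
3. the same two bounds under an **arbitrary matroid constraint**, whereas [6] bounds only the average.

The key idea comes from the safe resource allocation method of Wu, Magnússon and Johansson [1]. They add an inverse barrier to the objective so that local feasible updates do not stall on the boundary. Since the augmented objective never increases, the barrier term of each single node stays bounded. We put an inverse barrier on the prices dual to the matching problem, and we store the reassignment history of each vertex in the coefficient of its barrier term. One global descent inequality then controls all vertices separately.

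Several other ingredients have precedents. Deriving short augmenting paths from slack in Hall's condition is due to [5, 6]. Choosing paths by past usage appears in [4], and exponential usage weights in online routing [12]. Our price step is an ascending auction [13], Lemma 2 uses region growing [14], and the random choice of a server resembles randomized paging [15].

### Paper Organization and Notation

Section 2 states the problem, exhibits two obstacles, and introduces the barrier function. Section 3 describes BAM, and Section 4 states its guarantees. Section 5 returns to the three examples, Section 6 concludes, and Section 7 contains the proofs.

*Notation.* The rank function of the matroid is $\operatorname{rk}$. If $I$ is independent and $I\cup\{s\}$ is not, $K(s,I)$ is the unique circuit in $I\cup\{s\}$. For a vector $z$ and an index set $U$, we write $z(U)=\sum_{v\in U}z_v$. The length of a path is the sum of the lengths of its vertices, including both ends. Throughout, $L=1+\ln n$.

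## 2 Problem, Challenges, and Solution

### 2.1 Problem Formulation

The servers form the ground set of a matroid. Clients arrive one at a time, and client $c$ reveals a set $N(c)$ of servers. A *matching* of a set $C$ of clients is an injective map $\mu$ such that $\mu(c)\in N(c)$ for all $c\in C$ and $\mu(C)$ is independent. If one exists, $C$ is *matchable*. Ordinary bipartite matching is the case in which every set of servers is independent. The model of [6] is the case in which the sets $N(c)$ are disjoint.

By Rado's theorem [16], $C$ is matchable if and only if
$$
\operatorname{rk}\Big(\bigcup_{c\in T}N(c)\Big)\ge |T|\qquad\forall\,T\subseteq C. \tag{1}
$$
Moreover, the matchable sets are the independent sets of a matroid on the clients [17]. We therefore *accept* a client exactly when it is matchable together with the previously accepted ones. The accepted clients then always form a matchable set of maximum size.

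After arrival $t$, the algorithm must output a matching $\mu^t$ of all accepted clients. The *recourse* $r_c$ of a client is the number of arrivals at which it changes server. The recourse $r_s$ of a server is the number of $t$ for which $\mu^t$ assigns it a client that $\mu^{t-1}$ did not assign it. A server thus also falls idle at most $r_s$ times.

**Assumption 1.**

(a) There are at most $n$ servers, where $n\ge2$ is known.

(b) Independence can be tested for any set of servers revealed so far.

(c) The instance is fixed before the algorithm makes its random choices.

Corollary 1 removes (a). Part (c) is used only for the bound on clients.

### 2.2 Challenges

**Protecting every server:** Always taking a shortest augmenting path can concentrate the changes on one server.

**Example 1.** Fix any deterministic tie-breaking rule. For $i=1,\dots,k$, let chain $i$ consist of $4i$ servers in a row and $4i-1$ clients, one adjacent to each consecutive pair. Add a hub server $s^\circ$, so that $n=1+2k(k+1)$.

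Once the chain clients have arrived, each chain has exactly one idle server. Choose a server $s_i$ of chain $i$ that is $2i$ positions away from it. Vacating $s_i$ moves $2i$ clients.

Now let $c_1,\dots,c_k$ arrive with $N(c_i)=\{s^\circ,s_i\}$. Client $c_1$ takes the hub. For $i\ge2$, giving the hub to $c_i$ and sending $c_{i-1}$ to $s_{i-1}$ moves $2i-1$ clients, while the alternative moves $2i$. Hence $r_{s^\circ}=k=\Theta(\sqrt n)$.

**Protecting every client:** No deterministic choice of paths can do this.

**Example 2.** Let $c$ be adjacent to all $n$ servers. Then let $n-1$ clients arrive, each adjacent only to the server that $c$ currently uses. Every deterministic algorithm has $r_c=n-1$. If the servers are instead claimed in uniformly random order, every randomized algorithm has $\mathbb E\,r_c\ge\sum_{j=2}^n1/j$.

Section 2.3.1 provides the room for randomization that Example 2 calls for. Section 2.3.2 provides path lengths that avoid the failure in Example 1.

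### 2.3 Solution to the Challenges

#### 2.3.1 Reserves and feasible updates

We let a client hold several servers and use a random one of them. A *reserve system* consists of pairwise disjoint sets $B_c\subseteq N(c)$ whose union $I$ is independent. We write $b_c=|B_c|$ and say that $c$ *owns* the servers in $B_c$. Selecting one server from each nonempty reserve always gives a matching.

A server $s\notin I$ is *free* if $I\cup\{s\}$ is independent. The *exchange graph* has the servers as vertices and two kinds of arcs:

- $s\to s'$ if $s\in B_c$ and $s'\in N(c)\setminus\{s\}$ for some $c$;
- $s\to s'$ if $s\notin I$, $s$ is not free, and $s'\in K(s,I)\setminus\{s\}$.

Let $\Pi=(s_0,\dots,s_m)$ be a path with $s_0\in N(a)$ and $s_m$ free. To *augment for client $a$ along $\Pi$*, we add $s_0$ to $B_a$ and, for each $s_i\in I$, let its previous owner replace $s_i$ by $s_{i+1}$. The next lemma adapts the standard matroid intersection argument [18, Ch. 41] to reserves.

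**Lemma 1.** *Give the servers positive lengths, and let $\mathcal A$ be a set of clients. Let $\Pi=(s_0,\dots,s_m)$ be shortest among all paths from $\bigcup_{a\in\mathcal A}N(a)$ to a free server, and choose $a\in\mathcal A$ with $s_0\in N(a)$. Then:*

1. *No client in $\mathcal A$ owns a server of $\Pi$, and no client owns two servers of $\Pi$.*
2. *Augmenting for $a$ along $\Pi$ gives a reserve system. The reserve of $a$ gains one server, each owner of a server of $\Pi$ swaps one server, and the other reserves are unchanged.*

**Proof:** See Appendix 7.1. □

#### 2.3.2 Transforming the dual problem by a barrier function

Let $\mathcal S$ be the set of servers adjacent to accepted clients, and let $\mathcal C$ be the set of clients with a nonempty reserve. Give each $s\in\mathcal S$ a price $p_s>0$, put $p_c=\min_{s\in N(c)}p_s$, and define
$$
f(p)=\int_0^\infty\operatorname{rk}\{s\in\mathcal S:p_s>\theta\}\,d\theta-\sum_{c\in\mathcal C}p_c .
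$$
For ordinary matching, the integral equals $p(\mathcal S)$. In general it is at least $p(J)$ for every independent set $J$. Taking $J$ to be the image of a matching gives
$$
f(p)\ge0,\qquad\text{and}\qquad f(p)\ge p_a\ \text{ for every accepted client } a\notin\mathcal C. \tag{2}
$$

Minimizing $f$ alone is uninformative, since its infimum is approached at the boundary point $p=0$. Following [1], we add an inverse barrier. Given positive weights $w_v$, let
$$
F=f(p)+\sum_{v\in\mathcal S\cup\mathcal C}\frac{w_v}{p_v},\qquad z_v=\frac{w_v}{p_v^2}. \tag{3}
$$

Prices take values in $\{1,2,4,\dots\}$. Let $\mathcal S_q$ be the set of servers of price $q$, and let $H_q$ be the set of servers of higher price. For $U\subseteq\mathcal S_q$, define
$$
T(U)=\{c\in\mathcal C:\ p_c=q,\ N(c)\cap\mathcal S_q\subseteq U\}.
$$
Suppose that we double the prices in $U$. Among the clients of $\mathcal C$, exactly those in $T(U)$ change price, and their prices double. The set $\{s:p_s>\theta\}$ changes only for $\theta\in[q,2q)$, where it grows from $H_q$ to $H_q\cup U$. Hence $F$ changes by $q\Delta_q(U)$, where
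$$
\Delta_q(U)=\operatorname{rk}(H_q\cup U)-\operatorname{rk}(H_q)-|T(U)|-\tfrac12z(U)-\tfrac12z(T(U)). \tag{4}
$$
The prices are *stable* if $\Delta_q(U)\ge0$ for all $q\le2n$ and all $U\subseteq\mathcal S_q$.

We limit the sizes of the reserves by
$$
z_c\ge4(b_c-1)\qquad\forall c\in\mathcal C, \tag{5}
$$
and we give server $s$ the length
$$
\ell(s)=\frac{w_s}{p_s}+\begin{cases}p_c\min\{z_c/b_c,\,6\}, & s\in B_c,\\ 0, & s\notin I.\end{cases} \tag{6}
$$
When no doubling decreases $F$, a free server can be reached cheaply, whatever the weights are.

**Lemma 2.** *Suppose that the prices are stable and (5) holds. From every server of price $P\le2n$, the exchange graph has a path to a free server of length at most $20LP$.*

**Proof:** See Appendix 7.2. □

## 3 Barrier Augmentation Method (BAM)

BAM alternates between lowering $F$ through the prices and augmenting along shortest paths under (6). An accepted client is *hungry* if it has no reserve yet, or if it belongs to $\mathcal C$ and $z_c>6b_c$. The step size is
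$$
\eta=\frac1{\lceil40L\rceil},\qquad\text{so that}\qquad 40L\le\frac1\eta\le41L. \tag{7}
$$

---

**Algorithm 1** Barrier Augmentation Method (BAM)

**Initialization:** $\mathcal S=\mathcal C=\emptyset$.

**When a client is accepted,** add each of its neighbours $s\notin\mathcal S$ to $\mathcal S$ with $p_s=w_s=1$. Then repeat the following steps.

1. **Price step.** While $\Delta_q(U)<0$ for some $q\le2n$ and $U\subseteq\mathcal S_q$, double the prices in $U$.
2. **Release step.** While some $c\in\mathcal C$ violates (5), delete one server from $B_c$.
3. **Stopping test.** If no client is hungry, output $\mu$ and wait for the next arrival.
4. **Augmentation step.** Let $\mathcal A$ be the set of hungry clients. Choose $\Pi$ and $a$ as in Lemma 1, with the lengths (6).
   - For each server $s$ of $\Pi$, set $w_s\leftarrow(1+\eta)w_s$.
   - For each client $c$ that owns a server of $\Pi$, set $w_c\leftarrow(1+\eta/b_c)w_c$.
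   - If $a\in\mathcal C$, set $w_a\leftarrow w_a-p_a^2/2$. Otherwise, add $a$ to $\mathcal C$ with $w_a=p_a^2/2$.
   - Augment for $a$ along $\Pi$.

**After every change of a reserve $B_c$:** if $\mu(c)$ is undefined or no longer in $B_c$, draw $\mu(c)$ uniformly from $B_c$.

---

All ties in Steps 1–4 are broken by fixed rules that do not read $\mu$. Prices, weights and reserves are therefore deterministic functions of the input.

The weight of a vertex grows whenever a path disturbs it, and later paths find it more expensive. A client whose weight becomes large relative to its price turns hungry and enlarges its reserve. A further disturbance of that reserve is then less likely to hit the server it uses.

**Remark 1 (Connection with balanced flows).** For ordinary matching, $\Delta_q(U)\ge0$ reads
$$
\sum_{s\in U}\big(1-\tfrac12z_s\big)\ge\sum_{c\in T(U)}\big(1+\tfrac12z_c\big).
$$
This is Hall's condition for a fractional assignment to cheapest neighbours in which server $s$ keeps $z_s/2$ of its capacity unused and client $c$ receives an extra $z_c/2$. The balanced flows of [5] spread slack as evenly as the graph allows and serve only in the analysis. Here the barrier directs slack to the vertices that have been disturbed most, and it determines the paths.

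## 4 Recourse Analysis

The analysis shows that $F\le2n$ at all times. By (2), this bounds each barrier term, and hence each weight.

**Theorem 1.** *Under Assumption 1, BAM runs in polynomial time and outputs a maximum matching after every arrival. In addition:*

1. *For every outcome of the draws, every server $s$ satisfies*
$$r_s\le250L^2.$$
2. *For every accepted client $c$ and every integer $u\ge0$,*
$$\Pr\big[r_c\ge3400L^2+2u\big]\le2^{-u}.$$

**Proof:** See Appendix 7.3. □

Since part 1 holds for every outcome, replacing the draws by fixed choices gives a deterministic algorithm with the same bound on servers. At most $n$ clients are accepted. For any fixed $\gamma>0$, part 2 therefore gives $\max_c r_c=O(\log^2n)$ with probability at least $1-n^{-\gamma}$. The constants have not been optimized.

The bounds in [5, 6] depend only on the number of matched clients, and they need no advance knowledge of it. The same can be achieved here.

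**Corollary 1.** *Suppose that only Assumptions 1(b)–(c) hold, and let $k\ge2$ be the final, unknown number of accepted clients. A polynomial-time algorithm maintains a maximum matching with $r_s=O(\log^2k)$ for every server and $\mathbb E\,r_c=O(\log^2k)$ for every client. For any fixed $\gamma>0$, it has $\max_c r_c=O(\log^2k)$ with probability at least $1-k^{-\gamma}$.*

**Proof:** Put $k_{-1}=0$ and $k_j=2^{2^j}$ for $j\ge0$. Stage $j$ lasts while the number of accepted clients lies in $(k_{j-1},k_j]$. In this stage, output the matching of a fresh copy of BAM with $n=k_j^2$, run on all accepted clients, including those of earlier stages. For this copy, replace each $N(c)$ by an independent subset of size $\min\{k_j,\operatorname{rk}N(c)\}$.

The replacement preserves (1). If some client of $T$ keeps $k_j$ neighbours, the rank is at least $k_j\ge|T|$. Otherwise every kept subset spans its $N(c)$, and the rank is unchanged.

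A change of stage adds at most one to each recourse. The last stage has $k_j\le k^2$. Thus there are $O(1+\log\log k)$ stages, and the values of $L^2$ sum to $O(\log^2k)$. Apply Theorem 1 to each copy. Summing its tail bound gives the expectation. Taking $u=\lceil(\gamma+2)\log_2k\rceil$ and a union bound over clients and stages gives the last claim. □

Summing over the clients recovers, in expectation, the total bound $O(k\log^2k)$ of [5, 6]. More generally, suppose that moving client $c$ costs a fixed amount $\alpha_c\ge0$. The expected total cost is then $O(\log^2k)\sum_c\alpha_c$, although the algorithm never sees the costs.

The lower bound of [2] and Example 2 show that neither bound in Theorem 1 can be replaced by $o(\log n)$. We do not determine the exact power of the logarithm.

## 5 Applications

We now apply Section 4 to the examples of Section 1.

**Application I (Content Delivery):** This is ordinary bipartite matching. Every server reloads $O(\log^2n)$ times. With high probability, every stream is interrupted $O(\log^2n)$ times.

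**Application II (Routing to a Gateway):** Let the network have $n$ arcs, with no loops and no arcs leaving the gateway. Make every arc a server. For each arc $e$ whose head $v$ is not the gateway, create a client $c_e$ adjacent to $e$ and to the arcs leaving $v$. These clients arrive first. A request at $v$ is a client adjacent to the arcs leaving $v$.

Arc-disjoint routes give a matching. Each request takes its first arc, and $c_e$ takes the arc that follows $e$, or $e$ itself if $e$ is unused.

Conversely, given a matching, start from the arc matched to a request and iterate $e\mapsto\mu(c_e)$. By injectivity, no arc repeats within or between these sequences. They are therefore arc-disjoint routes ending at the gateway.

The forwarding entry of $e$ is $\mu(c_e)$. With high probability, every entry is rewritten $O(\log^2n)$ times, and no capacity is ever exceeded. A whole route depends on many entries and may change more often.

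**Application III (Partition into Forests):** Use a server $(e,i)$ for each edge $e$ and colour $i$. Let the matroid be the direct sum of one graphic matroid per colour, as in [6]. Edge $e$ is a client adjacent to all servers $(e,i)$.

If $k$ edges are accepted, Corollary 1 shows that with high probability every edge is recoloured $O(\log^2k)$ times, regardless of the size of the palette. No spare colours are needed. The same argument applies to partitioning any matroid into independent sets.

## 6 Conclusion

An exactly maximum matching can be maintained under client arrivals with polylogarithmic recourse at every vertex, even under a matroid constraint. The worst-case bound for a server drops from $O(\sqrt n)$ to $O(\log^2n)$, and randomization gives clients the same protection. The inverse barrier plays two roles: its local optimality conditions supply short augmenting paths, and its value bounds the history of each vertex.

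## 7 Appendix

### 7.1 Proof of Lemma 1

Lengths are positive, so $\Pi$ has no shortcut, that is, no arc $s_i\to s_j$ with $j>i+1$. Since $s_m$ is free, every owned server of $\Pi$ has a successor on $\Pi$.

If $a'\in\mathcal A$ owned $s_i$, then $s_{i+1}\in N(a')$, and $(s_{i+1},\dots,s_m)$ would be a shorter admissible path. If one client owned $s_i$ and $s_j$ with $i<j$, then $s_i\to s_{j+1}$ would be a shortcut. This proves part 1.

In the augmentation, every server of $\Pi\cap I$ is given up by its owner. Server $s_0$ is acquired by $a$. For $j\ge1$, server $s_j$ is acquired by the previous owner of $s_{j-1}$ if $s_{j-1}\in I$, and by nobody otherwise. The reserves thus remain disjoint subsets of the neighbourhoods, and by part 1 they change as claimed.

It remains to check independence. Let $x_1,\dots,x_h$ be the servers of $\Pi\setminus I$ other than $s_m$, in path order. Let $y_j\in I$ be the successor of $x_j$. The new union of the reserves is
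$$
\big(I\setminus\{y_1,\dots,y_h\}\big)\cup\{x_1,\dots,x_h,s_m\}.
$$
We have $y_j\in K(x_j,I)$. Since there are no shortcuts, $y_{j'}\notin K(x_j,I)$ for $j'>j$.

Replace $y_j$ by $x_j$ in the order $j=h,h-1,\dots,1$. Just before exchange $j$, the current set still contains $K(x_j,I)\setminus\{x_j\}$. The exchange therefore preserves both independence and span. Finally, $s_m$ lies outside the span of $I$, so it can be added. □

### 7.2 Proof of Lemma 2

Fix a price $q\le2n$, and put $\lambda_s=\ell(s)/q$ for $s\in\mathcal S_q$. Call $s\in\mathcal S_q$ an *exit* if it is free or has an arc to a server of lower price. We first derive an expansion inequality from stability. We then use it to reach an exit, and finally we descend through the prices.

**Part 1: expansion.** Let $W\subseteq U\subseteq\mathcal S_q$. Suppose that $W$ contains no exit and that every arc from $W$ into $\mathcal S_q$ ends in $U$. We claim that
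$$
\lambda(U)\le10\,|U\setminus W|. \tag{8}
$$

Let $T$ be the set of owners of the servers in $W\cap I$. Suppose that $c$ owns $s\in W$. There is an arc from $s$ to every other server of $N(c)$. Since $s$ is not an exit, $p_c=q$, and by the hypothesis on arcs, $N(c)\cap\mathcal S_q\subseteq U$. Thus $T\subseteq T(U)$.

Next, let $s\in W\setminus I$. It is not free, and every element of $K(s,I)\setminus\{s\}$ has price at least $q$. Those of price $q$ lie in $U$. Hence $s$ is spanned by $H_q\cup(U\cap I)$, and
$$
\operatorname{rk}(H_q\cup U)-\operatorname{rk}(H_q)\le|U\setminus W|+|W\cap I|\le|U\setminus W|+\sum_{c\in T}b_c .
$$
Combining this with $\Delta_q(U)\ge0$, $T\subseteq T(U)$ and (5) yields
$$
\tfrac12z(U)+\tfrac12z(T)\le|U\setminus W|+\sum_{c\in T}(b_c-1)\le|U\setminus W|+\tfrac14z(T).
$$
Therefore
$$
z(U)+z(T)\le4\,|U\setminus W|. \tag{9}
$$

If $c$ owns $s\in\mathcal S_q$, then $p_c\le q$, and (6) gives $\lambda_s\le z_s+\min\{z_c/b_c,6\}$. If $s\notin I$, then $\lambda_s=z_s$. Bounding the minimum by $z_c/b_c$ on $W$ and by $6$ on $U\setminus W$, we obtain
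$$
\lambda(U)\le z(U)+z(T)+6\,|U\setminus W|.
$$
Together with (9), this proves (8).

**Part 2: reaching an exit.** Fix $s_0\in\mathcal S_q$, and consider only the servers reachable from $s_0$ inside $\mathcal S_q$. Let $\delta(s)$ be the least $\lambda$-length of a path from $s_0$ to $s$ inside $\mathcal S_q$. Let $\rho^\star$ be the least value of $\delta$ at an exit, with $\rho^\star=\infty$ if no exit is reachable. We show that $\rho^\star\le10L$.

For $0\le\rho<\rho^\star$, define
$$
W_\rho=\{s:\delta(s)\le\rho\},\qquad U_\rho=\{s:\delta(s)-\lambda_s\le\rho\},
$$
$$
V(\rho)=\sum_{s\in U_\rho}\min\{\lambda_s,\ \rho-\delta(s)+\lambda_s\}.
$$
An arc $s\to s'$ inside $\mathcal S_q$ gives $\delta(s')-\lambda_{s'}\le\delta(s)$. Hence (8) applies to $W_\rho\subseteq U_\rho$.

The function $V$ is continuous and piecewise linear, with $V(0)=0$ and right derivative $V'(\rho)=|U_\rho\setminus W_\rho|$. By (8),
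$$
V(\rho)\le\lambda(U_\rho)\le10\,V'(\rho)\le10n. \tag{10}
$$
Since $s_0\in U_\rho$, we have $\lambda(U_\rho)>0$. The integer $V'(\rho)$ is therefore at least $1$.

Suppose that $\rho^\star>10L$. Then $V(10)\ge10$. Integrating $V'\ge V/10$ gives, for $10L<\rho<\rho^\star$,
$$
V(\rho)\ge10\,e^{\rho/10-1}>10n,
$$
which contradicts (10). Thus $s_0$ has a path to an exit of $\ell$-length at most $10Lq$.

**Part 3: descending through the prices.** Start at the given server of price $P$ and go to an exit as in Part 2. If the exit is not free, follow an arc to a server of lower price and repeat. The prices visited are distinct powers of two between $1$ and $P$. The process therefore ends at a free server, with total length at most
$$
10L\,(P+P/2+P/4+\cdots)\le20LP. \qquad\square
$$

### 7.3 Proof of Theorem 1

#### 7.3.1 Feasibility and descent

We prove by induction over the operations of BAM that the following statements hold.

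- The reserves form a reserve system, $B_c\neq\emptyset$ for all $c\in\mathcal C$, and all weights are positive.
- Condition (5) holds at the start of every price step.
- The function $F$ satisfies
$$
F\le2|\mathcal S|\le2n. \tag{11}
$$

A new server has price and weight $1$. It raises the integral in $f$ by at most $1$ and the barrier by $1$, and it changes no price of a client in $\mathcal C$. A price step only decreases $F$.

A release changes neither $F$ nor any $\Delta_q$. It requires $4(b_c-1)>z_c>0$, so it leaves $B_c$ nonempty. After Steps 1 and 2, the prices are therefore stable and (5) holds.

Now consider an augmentation step. Every hungry client $c$ has $p_c\le2n$. If $c\notin\mathcal C$, this follows from (2) and (11). If $c\in\mathcal C$, then $z_c>6$, and so
$$
p_c<p_cz_c=w_c/p_c\le F\le2n.
$$
By Lemma 2, a cheapest neighbour of each hungry client $c$ has a path to a free server of length at most $20Lp_c$. Hence $\Pi$ exists. Being shortest among all these paths, it satisfies
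$$
\ell(\Pi)\le20Lp_a. \tag{12}
$$

By Lemma 1, the new reserves form a reserve system. The same lemma shows that the owners of the servers of $\Pi$ are distinct and not hungry. Each such owner $c$ has $z_c/b_c\le6$, so its term in (6) equals $w_c/(b_cp_c)$. The two multiplicative weight updates therefore raise $F$ by exactly $\eta\,\ell(\Pi)$. By (7) and (12), this is at most $p_a/2$.

The update for $a$ lowers $F$ by exactly $p_a/2$. If $a\in\mathcal C$, its barrier term drops by this amount. Otherwise $f$ drops by $p_a$ and a barrier term $p_a/2$ appears. Thus $F$ does not increase.

The step also preserves (5) and positivity of the weights:

- An owner of a server of $\Pi$ keeps its reserve size and gains weight.
- A client that joins $\mathcal C$ has $b_a=1$ and $z_a=1/2$.
- If the reserve of $a$ grows from size $b\ge1$ to $b+1$, its new value of $z_a$ exceeds $6b-\frac12\ge4b$.

This completes the induction.

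Only prices of at most $2n$ are doubled, so all prices stay at most $4n$. By (2), (3) and (11),
$$
w_v\le p_vF\le8n^2\qquad\forall v\in\mathcal S\cup\mathcal C. \tag{13}
$$

#### 7.3.2 Servers

Suppose that $s$ lies on $R$ augmenting paths. Then $w_s=(1+\eta)^R$. Using $\ln(1+\eta)\ge\eta/2$, (7) and (13), we get
$$
R\le\frac{2\ln(8n^2)}{\eta}\le2\cdot3L\cdot41L\le250L^2. \tag{14}
$$

Server $s$ enters a reserve only when it lies on an augmenting path. During one stay in a reserve $B_c$, it is drawn at most once, because $c$ keeps it until it leaves $B_c$. Each arrival counted by $r_s$ involves a draw of $s$. Hence $r_s\le R$, which proves part 1.

#### 7.3.3 Termination and running time

By (14), there are $O(nL^2)$ augmentations in total. Each enlarges $I$ by one and each release shrinks it by one, so there are no more releases than augmentations. There are at most $n\log_2(4n)$ doubling operations.

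The loop therefore stops after every arrival. At that point no client is hungry, so all accepted clients have nonempty reserves and $\mu$ is a maximum matching.

The function $\Delta_q$ is submodular. Indeed, its rank term is submodular, $z(U)$ is modular, and the indicator of $N(c)\cap\mathcal S_q\subseteq U$ is supermodular and has a negative coefficient. Submodular functions can be minimized in polynomial time from an evaluation oracle [18, Ch. 45]. The acceptance test is an instance of matroid intersection, which is also polynomial [18, Ch. 41], and Step 4 is a shortest-path computation.

Each weight undergoes polynomially many additions or multiplications by rationals of $O(\log n)$ bits. All numbers therefore have polynomial size.

#### 7.3.4 Clients

Fix an accepted client $c$. By Assumption 1(c) and the tie-breaking convention, the sequence of values of $B_c$ is deterministic. It starts with a singleton. Each later *change* is a release, an addition or a swap, so it removes at most one server and adds at most one.

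Charge each change $1/b$, where $b$ is the size of $B_c$ just before it. Let $\tau_{\rm rel}$, $\tau_{\rm add}$ and $\tau_{\rm swap}$ be the total charges of the three kinds, and let $\tau$ be their sum. We first bound $\tau$ and then bound the number of draws in terms of $\tau$.

**Part 1: proof that $\tau\le339L^2$.**

**Step 1 (releases).** Consider a price step that multiplies $p_c$ by $2^j$, where $j\ge0$. Suppose that the following release step reduces the size of $B_c$ from $b$ to $b'<b$.

Condition (5) held before the price step, so afterwards $z_c\ge4(b-1)/4^j$. The last release took place at size $b'+1$, so $z_c<4b'$. Hence $b-1<4^jb'$, and by integrality $b\le4^jb'$. These releases are charged
$$
\sum_{i=b'+1}^{b}\frac1i\le\ln\frac b{b'}\le j\ln4 .
$$
The price $p_c$ never decreases and stays in $[1,4n]$. Summing over all price steps gives
$$
\tau_{\rm rel}\le2\ln(4n)\le3L.
$$

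**Step 2 (additions).** The harmonic sum $\sum_{i=1}^{b_c}1/i$ starts at $1$ and never exceeds $L$. A release lowers it by exactly its charge. An addition raises it by $1/(b+1)$, which is at least half its charge. Therefore
$$
\tau_{\rm add}\le2(\tau_{\rm rel}+L)\le8L.
$$

**Step 3 (swaps).** A swap raises $\ln w_c$ by $\ln(1+\eta/b)\ge\eta/(2b)$. An addition occurs only when $z_c>6b$, so it multiplies $w_c$ by
$$
1-\frac1{2z_c}\ge1-\frac1{12b}\ge e^{-1/(10b)}.
$$
Nothing else changes $w_c$. It starts at a value of at least $1/2$ and satisfies (13). Hence
$$
\frac\eta2\,\tau_{\rm swap}\le\ln(16n^2)+\frac{\tau_{\rm add}}{10}\le4L.
$$
By (7), $\tau_{\rm swap}\le328L^2$. Adding the three bounds gives $\tau\le339L^2$.

**Part 2: counting the draws.** Split the changes into consecutive blocks as follows. A block that starts when $B_c$ has size $b$ consists of the next $h=\lceil b/4\rceil$ changes. The last block may be shorter.

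Before each change in the block, the size is at most $b+h-1\le5b/4$. A complete block thus has charge at least $1/5$. The number $J$ of blocks is deterministic and satisfies
$$
J\le5\tau+1\le1700L^2. \tag{15}
$$

Let $X$ be the number of draws for $c$ after its initial assignment, so that $r_c\le X$. Each of these draws belongs to the block of the change that caused it. Call a draw *bad* if a later change in the same block removes the drawn server. Every draw in a block except the last is bad, so at most $J$ draws are not bad.

Consider a draw caused by the $i$th change of a block. If $i=h$, it cannot be bad. If $i<h$, the reserve has at least $b-i$ servers, and the remaining changes of the block remove a fixed subset of at most $h-i$ of them. Conditionally on all earlier draws, the draw is therefore bad with probability at most
$$
\frac{h-i}{b-i}\le\frac{h-1}{b-1}\le\frac14 .
$$
Whether a draw is bad is determined when it is made, because the future reserves are deterministic.

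Put $x=2J+2u$. Let $Y$ be the number of bad draws among the first $x$, where a draw that never takes place counts as not bad. Successive conditioning gives $\mathbb E\,2^Y\le(5/4)^x$. If $X\ge x$, then $Y\ge x-J$. By Markov's inequality,
$$
\Pr[X\ge x]\le2^{J}\Big(\frac58\Big)^{x}=2^J\Big(\frac{25}{64}\Big)^{J+u}\le2^{-u}.
$$
Together with (15), this proves part 2. □
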